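\documentclass{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amssymb, amsmath}
\usepackage{enumerate}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lema}[teo]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}

\title{Orthants and the Blaschke--Lebesgue Problem on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Among all plane figures of a given constant width, the Reuleaux triangle has the least area. This theorem of Blaschke and Lebesgue is more than a century old, and the search for its analogue in higher dimensions has guided much of the theory of bodies of constant width; see the book \cite{MMO}. In $\R^3$, Bonnesen and Fenchel proposed the two Meissner solids as the minimizers (recent estimates can be found in \cite{J}). In high dimensions, the lower bound of Schramm \cite{Sc} and the examples of Arman, Bondarenko, Nazarov, Prymak and Radchenko \cite{ABNPR} place the least volume between two exponentially small multiples of the volume of the ball.

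One difficulty is that the natural candidate does not have constant width. Opposite edges of the Reuleaux tetrahedron are too far apart and must be reshaped, either as Meissner did or, more generally, by means of confocal quadrics, as in the peabodies of Arelio, Montejano and Oliveros \cite{AMO}. On the sphere $\Sph$ there is a width for which no such surgery is needed. The Reuleaux simplex of width $\pi/2$ is the \emph{orthant}
\[\{x\in\Sph\mid x_1\geq0,\dots,x_n\geq0\},\]
and it has constant width in every dimension. K.~Bezdek conjectured that it has the least volume among all spherical bodies of constant width $\pi/2$; see \cite{B} and the account in \cite{HPS}. On $\mathbb{S}^2$ this is a case of the spherical Blaschke--Lebesgue theorem of Leichtweiss \cite{Lw}, and also of a theorem of Bezdek and Blekherman on minimal width \cite{BB}. In higher dimensions, lower bounds were given by Bezdek \cite{B}, and exponential bounds were recently obtained by Hall, Prymak and Sujsuntinukul \cite{HPS}.

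In this paper we prove Bezdek's conjecture in every dimension, together with its equality case and under a weaker hypothesis.

\medskip
\begin{quote}
\emph{For every $n\geq2$, a convex body in $\Sph$ of constant width $\pi/2$, or merely of minimal width at least $\pi/2$, covers at least the fraction $2^{-n}$ of the sphere. Equality holds only for the congruent copies of the orthant.}
\end{quote}
\medskip

\noindent In particular, the orthant has the smallest solid angle among all self-dual cones of $\R^n$. As far as we know, this is the first Blaschke--Lebesgue problem without a symmetry assumption to be solved exactly in all dimensions. We do not address the Euclidean problem.

Behind the proof lies a Hamiltonian flow. We take two correlated Gaussian vectors, confine both to the cone over the body, and regard one of them as a position and the other as a momentum. An identity valid along every trajectory bounds the rate at which the probability of confinement changes with the correlation. Comparing independent vectors with equal ones then bounds the square of the volume from below by a multiple of the volume itself. Interpolation in the correlation is a classical device, going back to Slepian \cite{Sl}. The idea that Hamiltonian dynamics on a product of dual convex sets may control their volumes comes from the work of Artstein-Avidan, Karasev and Ostrover on Mahler's conjecture \cite{AKO}, although we use no symplectic capacities.

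In Section \ref{curves} we prove the identity, which concerns an arbitrary pair of curves in $\R^n$. In Section \ref{flows} we attach a flow to a pair of cones and average the identity over its trajectories. Next, in Section \ref{volume}, we obtain a monotonicity theorem and deduce the volume bound. Section \ref{equality} shows that the orthant is the only extremal body. Finally, in Section \ref{general} we give consequences for arbitrary convex bodies and their polars, for larger widths, and for Gaussian vectors with nonnegative correlations.

\section{Coupled Curves}\label{curves}

Throughout the paper, $\theta$ denotes an angle and we abbreviate
\[s=\sin\theta \quad\quad\text{and}\quad\quad c=\cos\theta.\]
Let $0<\theta<\pi$ and let $p,q\colon[0,\theta]\to\R^n$ be two curves of class $C^1$. We define their \emph{forces} by
\begin{equation}\label{forces}
\alpha=q+cp-sp' \quad\quad\text{and}\quad\quad \beta=p+cq+sq'.
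\end{equation}
Both forces vanish for the scalar curves $p(t)=\sin t$ and $q(t)=\sin(\theta-t)$, which describe an arc of ellipse crossing the positive quadrant from one axis to the other. The next theorem compares an arbitrary pair of curves with this arc.

\begin{teo}\label{teoidentity}
Let $p,q,\alpha,\beta$ be as above, and put
\[\begin{aligned}
v(t)&=p(t)\sin t-q(t)\sin(\theta-t),\\
\Lambda(p,q)&=\int_0^\theta\Big(|p(t)|^2\sin t\,\sin(\theta-t)-\ip{p(t)}{q(t)}\sin^2(\theta-t)\Big)\,dt.
\end{aligned}\]
\begin{enumerate}[a)]
\item We have
\[\begin{aligned}
s\,\Lambda(p,q)={}&\frac12\Big|\int_0^\theta v(t)\,dt\Big|^2
+\int_0^\theta\!\!\int_0^t\ip{\beta(\tau)}{\alpha(t)}\sin\tau\,\sin(\theta-t)\,d\tau\,dt\\
&-s\int_0^\theta\ip{q(t)}{\alpha(t)}\sin t\,\sin(\theta-t)\,dt.
\end{aligned}\]
\item If $\ip{\beta(\tau)}{\alpha(t)}\geq0$ and $\ip{q(t)}{\alpha(t)}\leq0$ whenever $0\leq\tau\leq t\leq\theta$, then $\Lambda(p,q)\geq0$.
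\end{enumerate}
\end{teo}

\begin{proof}
Define
\[F(t)=p(t)\sin(\theta-t),\quad\quad G(t)=q(t)\sin t,\quad\quad V(t)=\int_0^t v(\tau)\,d\tau.\]
Then $F(\theta)=G(0)=V(0)=0$ and $\Lambda(p,q)=\int_0^\theta\ip{v}{F}\,dt$. From
\[c\sin(\theta-t)-s\cos(\theta-t)=-\sin t \quad\text{and}\quad c\sin t-s\cos t=-\sin(\theta-t)\]
and \eqref{forces}, we obtain
\begin{align}
\alpha(t)\sin(\theta-t)&=-v(t)-sF'(t),\label{eqalpha}\\
\beta(t)\sin t&=v(t)+sG'(t).\label{eqbeta}
\end{align}
Integrating \eqref{eqbeta} gives
\[\int_0^t\beta(\tau)\sin\tau\,d\tau=V(t)+sG(t).\]
Hence the double integral in a) is equal to
\begin{equation}\label{twoterms}
\int_0^\theta\ip{V(t)}{\alpha(t)}\sin(\theta-t)\,dt+s\int_0^\theta\ip{q(t)}{\alpha(t)}\sin t\,\sin(\theta-t)\,dt.
\end{equation}
By \eqref{eqalpha}, the first term of \eqref{twoterms} is
\[-\int_0^\theta\ip{V}{V'}\,dt-s\int_0^\theta\ip{V}{F'}\,dt=-\frac12|V(\theta)|^2+s\int_0^\theta\ip{v}{F}\,dt,\]
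where the integration by parts produces no boundary term because $V(0)=F(\theta)=0$. This proves a). Since $s>0$ and all the sines in a) are nonnegative, b) follows.
\end{proof}

\section{The Flow of an Obtuse Pair of Cones}\label{flows}

\subsection{Obtuse Pairs}

By a \emph{cone} we mean a closed convex cone in $\R^n$, $n\geq1$, with apex at the origin and nonempty interior. Its \emph{dual} is
\[C^*=\{y\in\R^n\mid\ip{x}{y}\geq0\text{ for every }x\in C\}.\]
The dual may have empty interior. Its nonzero elements are the inner normals of the support hyperplanes of $C$, and $C^{**}=C$.

\begin{defn}
Two cones $C$ and $D$ form an \emph{obtuse pair} if $\ip{\beta}{\alpha}\geq0$ for every $\beta\in C^*$ and every $\alpha\in D^*$. A cone $C$ is \emph{obtuse} if $(C,C)$ is an obtuse pair; that is, if $C^*\subset C$.
\end{defn}

Every self-dual cone is obtuse. Note that for $n\geq3$ an obtuse cone need not contain a copy of $[0,\infty)^n$. The circular cone of half-angle $\pi/4$ is an example.

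\subsection{Soft Walls}

We will replace the boundary of a cone $C$ by a steep potential. Let $\Pi_C(x)$ be the point of $C$ nearest to $x$, and let
\[U_C(x)=\tfrac12\dist(x,C)^2.\]
As for every closed convex set, $\Pi_C$ is $1$-Lipschitz and $U_C$ is of class $C^1$, with $\nabla U_C(x)=x-\Pi_C(x)$.

\begin{lema}\label{lemwall}
For every $x\in\R^n$, we have $-\nabla U_C(x)\in C^*$ and $\ip{x}{\nabla U_C(x)}\geq0$.
\end{lema}

\begin{proof}
Write $a=\Pi_C(x)$. Then $\ip{x-a}{y-a}\leq0$ for every $y\in C$. The choices $y=0$ and $y=2a$ show that $\ip{x-a}{a}=0$. Therefore $\ip{x-a}{y}\leq0$ for every $y\in C$, and $\ip{x}{x-a}=|x-a|^2$.
\end{proof}

\subsection{The Flow}

Let $C$ and $D$ be cones and let $0<\theta<\pi$. On $\R^n\times\R^n$ consider the positive definite quadratic form
\[Q_\theta(p,q)=\tfrac12|p|^2+\tfrac12|q|^2+c\ip{p}{q}\]
and, for $k>0$, the Hamiltonian
\[H_k(p,q)=Q_\theta(p,q)+kU_C(p)+kU_D(q).\]
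We study the system
\begin{equation}\label{system}
\begin{aligned}
sp'&=\nabla_qH_k=q+cp+k\nabla U_D(q),\\
sq'&=-\nabla_pH_k=-p-cq-k\nabla U_C(p).
\end{aligned}
\end{equation}
Its right-hand side is globally Lipschitz, so the solutions are of class $C^1$, exist for all times, and define a flow $\Phi_t$.

\begin{lema}\label{lemflow}
The flow $\Phi_t$ preserves the measure $e^{-H_k}\,dp\,dq$.
\end{lema}

\begin{proof}
By the chain rule, $H_k$ is constant along the solutions of \eqref{system}. It remains to check that $\Phi_t$ preserves Lebesgue measure. For a smooth Hamiltonian this is Liouville's theorem. Let $\Phi^\varepsilon_t$ be the flow of a mollification of $H_k$ at scale $\varepsilon$. The mollified gradients have a common Lipschitz constant and converge uniformly to $\nabla H_k$. By Gronwall's inequality, $\Phi^\varepsilon_{\pm t}\to\Phi_{\pm t}$ uniformly, for each fixed $t$. If $f$ is continuous with compact support, the functions $f\circ\Phi_t^\varepsilon$ therefore converge uniformly to $f\circ\Phi_t$, and their supports stay in a compact set. Thus $\int f\circ\Phi_t=\lim_{\varepsilon\to0}\int f\circ\Phi_t^\varepsilon=\int f$.
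\end{proof}

\subsection{Averaging over the Trajectories}

Put
\[A=\int_0^\theta\sin t\,\sin(\theta-t)\,dt=\frac{s-\theta c}{2},\quad\quad
B=\int_0^\theta\sin^2(\theta-t)\,dt=\frac{\theta-sc}{2}.\]
The following theorem is the only place where obtuseness enters the proof of the volume bound.

\begin{teo}\label{teocorrelation}
If $(C,D)$ is an obtuse pair and $0<\theta<\pi$, then
\[B\int_{C\times D}\ip{p}{q}\,e^{-Q_\theta}\,dp\,dq\leq A\int_{C\times D}|p|^2\,e^{-Q_\theta}\,dp\,dq.\]
\end{teo}

\begin{proof}
Let $(p(t),q(t))$ be a solution of \eqref{system}. Comparing \eqref{system} with \eqref{forces}, we see that its forces are
\[\alpha(t)=-k\nabla U_D(q(t)) \quad\quad\text{and}\quad\quad \beta(t)=-k\nabla U_C(p(t)).\]
By Lemma \ref{lemwall}, $\alpha(t)\in D^*$, $\beta(t)\in C^*$ and $\ip{q(t)}{\alpha(t)}\leq0$. Since the pair is obtuse, $\ip{\beta(\tau)}{\alpha(t)}\geq0$ for all $\tau$ and $t$. Theorem \ref{teoidentity} b) now gives
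\begin{equation}\label{pathwise}
\int_0^\theta\Big(|p(t)|^2\sin t\,\sin(\theta-t)-\ip{p(t)}{q(t)}\sin^2(\theta-t)\Big)\,dt\geq0.
\end{equation}

Integrate \eqref{pathwise} over the initial point $(p(0),q(0))$ with respect to $e^{-H_k}\,dp\,dq$. By Lemma \ref{lemflow}, the integrals of $|p(t)|^2$, $|q(t)|^2$ and $\ip{p(t)}{q(t)}$ do not depend on $t$, and they are finite because $H_k\geq Q_\theta$. So Fubini's theorem applies and yields
\[\int_{\R^n\times\R^n}\big(A|p|^2-B\ip{p}{q}\big)\,e^{-H_k}\,dp\,dq\geq0.\]
As $k\to\infty$, the function $e^{-H_k}$ decreases to $e^{-Q_\theta}$ on $C\times D$ and to $0$ elsewhere. Dominated convergence finishes the proof.
\end{proof}

\section{The Volume of a Body of Constant Width $\pi/2$}\label{volume}

\subsection{Two Correlated Gaussian Vectors}

Let $\gamma$ be the standard Gaussian measure on $\R^n$, and let $X$ and $Y$ be independent random vectors with law $\gamma$. For two cones $C,D$ and $0<\theta\leq\pi$, define
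\[P(\theta)=\Prob\big(X\in C\ \text{ and }\ {-cX+sY}\in D\big).\]
Since $\gamma(\partial D)=0$, the function $P$ is continuous, and
\begin{equation}\label{ends}
P(\pi/2)=\gamma(C)\gamma(D),\quad\quad P(\pi)=\gamma(C\cap D).
\end{equation}
For $0<\theta<\pi$, write
\[I(\theta)=\int_{C\times D}e^{-Q_\theta}\,dp\,dq>0,\]
and let $M(\theta)$ and $N(\theta)$ be the mean values of $\ip{p}{q}$ and $|p|^2$, respectively, for the probability measure $I(\theta)^{-1}e^{-Q_\theta}\,dp\,dq$ on $C\times D$.

\begin{lema}\label{lemderivative}
For $0<\theta<\pi$,
\[(\log P)'(\theta)=\frac{nc}{s}+sM(\theta) \quad\quad\text{and}\quad\quad N(\theta)+cM(\theta)=n.\]
\end{lema}

\begin{proof}
The pair $(X,-cX+sY)$ has density $(2\pi s)^{-n}\exp(-Q_\theta/s^2)$. The set $C\times D$ is invariant under multiplication by $s$, so
\[P(\theta)=\Big(\frac{s}{2\pi}\Big)^nI(\theta).\]
Since $\partial Q_\theta/\partial\theta=-s\ip{p}{q}$, we have $(\log I)'=sM$, and the first formula follows. For the second one, note that
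\[\lambda^n\int_{C\times D}e^{-Q_\theta(\lambda p,q)}\,dp\,dq=I(\theta)\quad\text{for every }\lambda>0,\]
and differentiate at $\lambda=1$.
\end{proof}

\begin{teo}\label{teomonotone}
If $(C,D)$ is an obtuse pair, then $P(\theta)/\theta^n$ is nonincreasing on $(0,\pi]$.
\end{teo}

\begin{proof}
By Theorem \ref{teocorrelation} and Lemma \ref{lemderivative}, $BM\leq AN=A(n-cM)$. Since
\[B+cA=\frac{\theta-sc+sc-\theta c^2}{2}=\frac{\theta s^2}{2},\]
this says that $M\leq n(s-\theta c)/(\theta s^2)$. Consequently,
\[(\log P)'(\theta)\leq\frac{nc}{s}+\frac{n(s-\theta c)}{\theta s}=\frac{n}{\theta}\]
on $(0,\pi)$. The endpoint $\theta=\pi$ is covered by continuity.
\end{proof}

For $C=D=[0,\infty)^n$ we have $P(\theta)=(\theta/2\pi)^n$, so Theorem \ref{teomonotone} is sharp at every $\theta$.

\begin{cor}\label{corcones}
If $(C,D)$ is an obtuse pair, then
\[\gamma(C)\gamma(D)\geq2^{-n}\gamma(C\cap D).\]
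In particular, every obtuse cone satisfies $\gamma(C)\geq2^{-n}$.
\end{cor}

\begin{proof}
By Theorem \ref{teomonotone}, $P(\pi/2)\geq2^{-n}P(\pi)$, and we apply \eqref{ends}. If $C=D$, we may divide by $\gamma(C)>0$.
\end{proof}

\subsection{Spherical Bodies}

Let $n\geq2$, let $d$ be the geodesic distance on $\Sph$, and let $\mu$ be the volume on $\Sph$, normalized by $\mu(\Sph)=1$. A \emph{convex body} in $\Sph$ is a set $K=C\cap\Sph$, where $C$ is a cone that contains no line. By rotation invariance, $\mu(K)=\gamma(C)$. The \emph{polar body} $K^*=C^*\cap\Sph$ consists of the centers of the closed hemispheres that contain $K$.

We follow Lassak \cite{La} for the notion of width. Two hemispheres with centers $\nu$ and $\nu'$ meet in a \emph{lune} of thickness $\pi-d(\nu,\nu')$. The \emph{minimal width} of $K$ is the least thickness of a lune containing $K$; that is,
\[\Delta(K)=\pi-\diam K^*.\]
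Therefore,
\begin{equation}\label{dictionary}
\Delta(K)\geq\pi/2\quad\text{if and only if}\quad C\text{ is obtuse}.
\end{equation}
The body $K$ has \emph{constant width} $w$ if, for every support hemisphere, the thinnest lune that it forms with another support hemisphere has thickness $w$. In that case $\Delta(K)=w$. Some authors require instead that $K$ be the intersection of the caps of radius $w$ centered at its points. For $w=\pi/2$ this says that $C=C^*$. With either definition, the orthant has constant width $\pi/2$, and the cone over any body of constant width $\pi/2$ is obtuse.

\begin{teo}\label{teomain}
Let $K\subset\Sph$ be a convex body of constant width $\pi/2$ or, more generally, of minimal width at least $\pi/2$. Then
\[\mu(K)\geq2^{-n},\]
and $2^{-n}$ is the volume of the orthant.
\end{teo}

\begin{proof}
By \eqref{dictionary}, the cone $C$ over $K$ is obtuse. By Corollary \ref{corcones}, $\mu(K)=\gamma(C)\geq2^{-n}$.
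\end{proof}

\section{The Orthant as the Only Extremal Body}\label{equality}

In the case of equality, the function $P$ is the same as for the orthant on the whole interval $[\pi/2,\pi]$. We will read the barycenter of the cone from one end of this interval, and a lower bound for its surface area from the other.

Let $n\geq2$ and let $C\neq\R^n$ be a cone. At almost every $x\in\partial C$, with respect to the $(n-1)$-dimensional Hausdorff measure $\mathcal{H}^{n-1}$, there is a unique inner unit normal $\nu(x)$. It satisfies $\nu(x)\in C^*$ and $\ip{x}{\nu(x)}=0$. Let $g$ be the density of $\gamma$, let $\sigma$ be the measure $\gamma(C)^{-1}g\,d\mathcal{H}^{n-1}$ on $\partial C$, and put
\[S=\sigma(\partial C) \quad\quad\text{and}\quad\quad m=\frac{1}{\gamma(C)}\int_Cx\,d\gamma(x).\]
The area of $\partial C$ inside a ball grows polynomially with the radius, so $S$ is finite. Since $\nabla g(x)=-xg(x)$, the divergence theorem gives
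\begin{equation}\label{barycenter}
m=\int_{\partial C}\nu\,d\sigma.
\end{equation}

\subsection{The Surface Area and the Barycenter}

\begin{lema}\label{lemnormals}
If $C$ is obtuse, then $S^2\leq n|m|^2$. If equality holds, there are orthonormal vectors $e_1,\dots,e_j$ such that
\[C=\{x\in\R^n\mid\ip{x}{e_i}\geq0\text{ for }i=1,\dots,j\}.\]
\end{lema}

\begin{proof}
The symmetric matrix $T=\int\nu\nu^{\mathsf T}\,d\sigma$ has trace $S$. As $C$ is obtuse, $0\leq\ip{\nu(x)}{\nu(y)}\leq1$. So, by \eqref{barycenter},
\[\begin{aligned}
|m|^2&=\iint\ip{\nu(x)}{\nu(y)}\,d\sigma(x)\,d\sigma(y)\\
&\geq\iint\ip{\nu(x)}{\nu(y)}^2\,d\sigma(x)\,d\sigma(y)=\operatorname{tr}(T^2)\geq\frac{S^2}{n}.
\end{aligned}\]

If equality holds, then $\ip{\nu(x)}{\nu(y)}\in\{0,1\}$ for almost every pair $(x,y)$. Hence any two points in the support of the image of $\sigma$ under $\nu$ are equal or orthogonal. This support is therefore an orthonormal set $\{e_1,\dots,e_j\}\subset C^*$. Let $O$ be the intersection of the half-spaces $\ip{x}{e_i}\geq0$, so that $C\subset O$. Almost every point of $\partial C$ lies in one of the hyperplanes $e_i^\perp$. A subset of full measure of $\partial C$ is dense in $\partial C$, so $\partial C$ lies in the union of these hyperplanes. Thus the interior of $O$, which is connected, meets $C$ and misses $\partial C$. It follows that $C=O$.
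\end{proof}

The next lemma is a case of an inequality of Ledoux \cite{Le}. We include the short proof.

\begin{lema}\label{lemledoux}
Let $D=C$. For $0<\varphi<\pi$,
\[1-\frac{P(\pi-\varphi)}{\gamma(C)}\leq\frac{\varphi S}{\sqrt{2\pi}}.\]
\end{lema}

\begin{proof}
Let $X_t=X\cos t+Y\sin t$. For each $t$, the vectors $X_t$ and $X_t'$ are independent and have law $\gamma$. If $u$ is smooth with bounded gradient, then
\begin{equation}\label{rotation}
\mathbb{E}\,|u(X_\varphi)-u(X_0)|\leq\int_0^\varphi\mathbb{E}\,|\ip{\nabla u(X_t)}{X_t'}|\,dt=\varphi\sqrt{\frac2\pi}\int|\nabla u|\,d\gamma.
\end{equation}
Take $u=\mathbf{1}_C*\rho_\varepsilon$, where $\rho_\varepsilon\geq0$ is an even, compactly supported mollifier. By the divergence theorem,
\[\nabla u(z)=\int_{\partial C}\rho_\varepsilon(z-x)\,\nu(x)\,d\mathcal{H}^{n-1}(x).\]
Hence $\int|\nabla u|\,d\gamma\leq\int_{\partial C}g*\rho_\varepsilon\,d\mathcal{H}^{n-1}$, which tends to $\gamma(C)S$ as $\varepsilon\to0$. The left side of \eqref{rotation} tends to
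\[\mathbb{E}\,|\mathbf{1}_C(X_\varphi)-\mathbf{1}_C(X_0)|=2\big(\gamma(C)-P(\pi-\varphi)\big),\]
and the lemma follows.
\end{proof}

\subsection{The Case of Equality}

\begin{teo}\label{teoequality}
If $C$ is an obtuse cone with $\gamma(C)=2^{-n}$, then $C$ is congruent to $[0,\infty)^n$. Consequently, equality holds in Theorem \ref{teomain} only when $K$ is congruent to the orthant.
\end{teo}

\begin{proof}
Take $D=C$. By \eqref{ends}, the function $P(\theta)/\theta^n$ has the value $(2\pi)^{-n}$ both at $\theta=\pi/2$ and at $\theta=\pi$. By Theorem \ref{teomonotone},
\begin{equation}\label{rigid}
P(\theta)=\Big(\frac{\theta}{2\pi}\Big)^n\quad\text{for }\pi/2\leq\theta\leq\pi.
\end{equation}
At $\theta=\pi/2$, the measure that defines $M(\theta)$ is a product measure, so $M(\pi/2)=|m|^2$. Lemma \ref{lemderivative} and \eqref{rigid} then give
\[|m|^2=(\log P)'(\pi/2)=\frac{2n}{\pi}.\]
On the other hand, Lemma \ref{lemledoux} and \eqref{rigid} give
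\[1-\Big(1-\frac{\varphi}{\pi}\Big)^n\leq\frac{\varphi S}{\sqrt{2\pi}}\quad\text{for }0<\varphi\leq\pi/2.\]
Dividing by $\varphi$ and letting $\varphi\to0$, we get $S\geq n\sqrt{2/\pi}$.

Therefore $S^2\geq n|m|^2$, and equality holds in Lemma \ref{lemnormals}. So $C$ is the intersection of $j$ half-spaces with orthonormal normals. Then $\gamma(C)=2^{-j}$, and hence $j=n$.
\end{proof}

\section{General Convex Bodies and Larger Widths}\label{general}

We end with three consequences of Corollary \ref{corcones}. The first one is a reverse Santal\'o inequality on the sphere. The product $\mu(K)\mu(K^*)$ can be arbitrarily small, but only if $K$ and $K^*$ have little in common.

\begin{cor}
Every convex body $K\subset\Sph$ satisfies
\[\mu(K)\,\mu(K^*)\geq2^{-n}\mu(K\cap K^*).\]
\end{cor}

\begin{proof}
Let $C$ be the cone over $K$. Since $C$ contains no line, $C^*$ has nonempty interior, and since $C^{**}=C$, the pair $(C,C^*)$ is obtuse. Apply Corollary \ref{corcones}.
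\end{proof}

Next we consider widths larger than $\pi/2$. Let $r_n$ be the radius of a cap of volume $2^{-n}$ in $\Sph$. The $n$-th root of the volume of a cap of radius $r<\pi/2$ tends to $\sin r$, so $r_n\to\pi/6$. We use the isoperimetric inequality on the sphere (see \cite{FLM}): among closed sets of a given volume, caps have $\delta$-neighborhoods of the least volume. The resulting bound is sharp for $w=\pi/2$; we do not claim that it is sharp for other widths.

\begin{cor}
Let $\pi/2\leq w<\pi$. The volume of a convex body $K\subset\Sph$ of minimal width $w$, and in particular of a body of constant width $w$, is at least that of a cap of radius $r_n+w/2-\pi/4$.
\end{cor}

\begin{proof}
Let $\delta=w/2-\pi/4$. The closed $\delta$-neighborhood $E$ of $K^*$ has diameter at most $\pi-w+2\delta=\pi/2$. Let
\[C'=\{x\in\R^n\mid\ip{x}{y}\geq0\text{ for every }y\in E\}.\]
The dual of $C'$ is the closed convex cone generated by $E$. Any two of its elements have a nonnegative inner product, so it contains no line. Thus $C'$ has nonempty interior and is obtuse. By Corollary \ref{corcones}, the set $L=C'\cap\Sph$ has volume at least $2^{-n}$.

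Every point of $L$ is at distance at most $\pi/2-\delta$ from every point of $K^*$. Hence the $\delta$-neighborhood of $L$ is contained in $K^{**}=K$, and the isoperimetric inequality finishes the proof.
\end{proof}

Finally, Slepian's inequality \cite{Sl} shows that $\ell$ centered, jointly Gaussian variables with nonnegative correlations are all nonnegative with probability at least $2^{-\ell}$. Our result replaces the number of variables by the rank.

\begin{cor}
Let $(\xi_1,\dots,\xi_\ell)$ be a centered Gaussian vector whose covariance matrix has nonnegative entries and rank $n\geq1$. Then
\[\Prob(\xi_1\geq0,\dots,\xi_\ell\geq0)\geq2^{-n}.\]
\end{cor}

\begin{proof}
We may assume that no $\xi_i$ vanishes identically. Write $\xi_i=\ip{X}{\nu_i}$, where $X$ is a standard Gaussian vector in $\R^n$ and $\ip{\nu_i}{\nu_j}\geq0$ for all $i$ and $j$. The set $C=\{x\mid\ip{x}{\nu_i}\geq0\text{ for every }i\}$ contains $\nu_1+\dots+\nu_\ell$ in its interior, and $C^*$ is generated by the vectors $\nu_i$. Thus $C$ is an obtuse cone, and the probability in question is $\gamma(C)\geq2^{-n}$.
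\end{proof}

\end{document}
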